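\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{ctn}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fj}{\mathfrak{j}}
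\newcommand{\ee}{\mathbf{e}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[Selmer groups of cyclic twists]{The distribution of Selmer groups of cyclic twists with arbitrary symmetries and applications to class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be an odd prime, and let $T$ be an $\ell$-adic Galois lattice over a number field whose reduction is semisimple and satisfies a cohomological condition that is automatic for large $\ell$. We show that the $\ell^\infty$-Selmer groups of the twists of $T$ by characters of order $\ell$ have a limiting distribution, and we express each of its moments in terms of local Gauss sums. No restriction is placed on the endomorphisms of $T$, on its self-dualities, or on congruences between its summands. We apply this to prove a Cohen--Lenstra--Martinet law at the bad prime $\ell$ over any number field, with any roots of unity.
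\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper does two things. The first is to find the distribution of Selmer groups in families of twists by characters of odd prime order $\ell$, whatever symmetries the twisted module may have. Morgan and Smith \cite{MS21} showed that the Cassels--Tate pairing for finite Galois modules is natural in the module and satisfies a duality identity. These properties constrain Selmer groups whenever two lattices are congruent, or a lattice is congruent to its dual. We show that, for a wide class of lattices, congruences and dualities account for the entire distribution.

The second is to apply this to class groups. In \cite{MS22}, Morgan and Smith showed that roots of unity force reciprocity laws on class groups. They also separated the $\ell$-class group of a cyclic extension of degree $\ell$ into a genus part and the Selmer group of a twist, with a view to extending the Cohen--Lenstra--Martinet heuristics to primes dividing the degree. For odd $\ell$, we find the law that results from these two phenomena and prove it.

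We describe the two results in turn.

\subsection{The distribution of Selmer groups}

\begin{notat}\label{not:main}
Fix a number field $F$ and an odd prime $\ell$. Take $\cO=\Z_\ell[\zeta]$, with $\zeta$ of order $\ell$, and take the uniformizer $\pi=\zeta-\zeta^{-1}$. Let $T$ be a finite free $\cO$-module with a continuous $\cO$-linear action of $G_F$. We assume that it is unramified outside a finite set $S$ of places containing those above $\ell$ and $\infty$. Put $A=T\otimes\Q_\ell/\Z_\ell$, and fix an $\cO$-subalgebra $\cE$ of $\End_{\cO[G_F]}T$.

For each $v\in S$, fix a character $\chi_v\colon G_v\to\langle\zeta\rangle$ and a divisible $\cE$-submodule $W_v$ of $H^1(G_v,A^{\chi_v})$. Take $\cF(X)$ to be the set of characters $\chi\colon G_F\to\langle\zeta\rangle$ with these restrictions for which the product of the ramified primes outside $S$ has norm at most $X$. For such $\chi$, the $\cE$-module $\Sel A^\chi$ consists of the classes in $H^1(G_F,A^\chi)$ that lie in $W_v$ for $v\in S$, vanish at the other primes where $\chi$ ramifies, and are unramified elsewhere.
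\end{notat}

The symmetries of $T$ are recorded by a ring with involution.

\begin{defn}\label{def:R}
For a finite $\cO[G_F]$-module $M$ put $M^\vee=\Hom(M,\mu_{\ell^\infty})$, and for a lattice put $T^\vee=\Hom(T,\Z_\ell(1))$. We let $\cO$ act on these through the conjugation $\zeta\mapsto\zeta^{-1}$, so that duality commutes with twisting. Take
\[U=(T\oplus\cO)\oplus(T\oplus\cO)^\vee.\]
Let $F_1/F$ be the extension cut out by $U/\pi U$, and let $\Delta$ be its Galois group. We call the composition factors of $U/\pi U$ the \emph{residual modules}. We call $T$ \emph{admissible} if $\Ext^1_{\F_\ell[\Delta]}(\Sigma,\Sigma')=0$ for all residual modules $\Sigma,\Sigma'$.

Take $R$ to be the $\cO$-subalgebra of $\End_\cO U$ generated by $G_F$ and the operators
\[\delta_g=(g-1)/\pi\qquad(g\in G_{F_1}).\]
Adjunction for the symmetric evaluation pairing on $U$ is an involution of $R$, so the dual of an $R$-module is an $R$-module. For a finite $R$-module $N$, take $\Alt(N)$ to be the group of alternating pairings $\beta\colon N\times N\to\mu_{\ell^\infty}$ for which the associated map $N\to N^\vee$ is $R$-linear.
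\end{defn}

A lattice is admissible if the image of $G_F$ in $\Aut(T/\pi T)$ has order prime to $\ell$. It is also admissible if $T/\pi T$ is semisimple and $\ell\ge 3\operatorname{rank}_\cO T+3$. Indeed, Guralnick \cite{Gur99} proved that a faithful representation in characteristic $\ell$ and dimension at most $\ell-2$ of a finite group with no nontrivial normal $\ell$-subgroup is semisimple. We may apply this to the sum of $T/\pi T$, $\mu_\ell$ and a given extension of residual modules.

Write $\ee$ for the standard embedding of $\Q/\Z$ in $\mathbb{C}^\times$. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose $T$ is admissible, and take $n\ge1$. There is a probability measure $\mu_n$ on the isomorphism classes of finite $\cE$-modules such that
\[\lim_{X\to\infty}\frac{\#\{\chi\in\cF(X):(\Sel A^\chi)[\pi^n]\cong G\}}{\#\cF(X)}=\mu_n(G)\]
for every $G$. For each finite $\cE$-module $H$ killed by $\pi^n$, the expected size of $\Hom_\cE(H,G)$ under $\mu_n$ is
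\begin{equation}\label{eq:main}
\sum_{N}\ \sum_{\beta\in\Alt(N)}\ \prod_{v\in S}\Bigg(\frac{1}{\#H^0(G_v,N^{\chi_v})}\sum_{x\in W_v(N)}\ee\big(\operatorname{inv}_v(x\cup_\beta x)\big)\Bigg).
\end{equation}
Here $N$ runs over the $R$-submodules of $\Hom_\cE(H,A)$, and $W_v(N)$ consists of the classes in $H^1(G_v,N^{\chi_v})$ that are sent into $W_v$ by evaluation at every element of $H$.
\end{thm}

The sum over $N$ reflects congruences, and the sum over $\beta$ reflects dualities. In the language of \cite{MS21}, each $\beta$ defines a theta group, and the Gauss sum measures how far the local conditions are from being isotropic for it. The proof identifies $\mu_n$ in terms of large Haar random Hermitian matrices over $R$; see Remark \ref{rmk:haar}. The theorem thus establishes, for these families and at every level, a version of the random Lagrangian heuristics of \cite{PR12,BKLPR}.

For an abelian variety $\mathcal{A}/F$, the module $\mathcal{A}[\ell]$ is semisimple for all large $\ell$ by the work of Faltings; see \cite{Zar85}. Taking $T=T_\ell\mathcal{A}\otimes\cO$ with the Kummer local conditions gives the following.

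\begin{cor}
Let $\mathcal{A}$ be any abelian variety over any number field. For all sufficiently large primes $\ell$ and all $n$, the $\pi^n$-torsion of the $\ell^\infty$-Selmer group of the twist $(\mathcal{A}\otimes\Z[\zeta])^\chi$ has a limiting distribution as $\chi$ varies in $\cF(X)$, with moments given by \eqref{eq:main}.
\end{cor}

Taking $T$ to be a direct sum and $\cE$ to be a power of $\cO$ gives joint distributions.

\begin{ex}
Take $F=\Q$, $S=\{\ell,\infty\}$, $\cE=\cO^2$ and $T=\cO(a)\oplus\cO(b)$, where $a\neq b$ are even and congruent modulo $\ell-1$. Impose no condition at $\ell$. Every $\beta$ in \eqref{eq:main} is then trivial, and the local factors are $\#N$ and $1/\#N$. So \eqref{eq:main} counts submodules for the ring of pairs in $\cO^2$ that are congruent modulo $\ell(a-b)/\pi$. These are the moments of the cokernels of two large square matrices over $\cO$ that are Haar random subject to this congruence.
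\end{ex}

The closest earlier work is that of Smith \cite{SmiI,SmiII}, who found the distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families in what he calls the non-self-dual and alternating cases; \cite{Ell26} is a survey. His hypotheses exclude further maps among the residual modules and their duals that are compatible with his connecting maps. Such maps are what produce the additional terms in \eqref{eq:main}. On the other hand, Smith treats $\ell=2$ and certain lattices whose reduction is not semisimple, and we do not. We also do not prove that the averages of $\#\Hom_\cE(H,\Sel A^\chi)$ over $\cF(X)$ converge; \eqref{eq:main} gives the moments of the limiting measure.

\subsection{Results on class groups}

Take $K/F$ to be a Galois extension whose group $\Theta$ has order prime to $\ell$, and put $w=\#\mu_{\ell^\infty}(K)$. Given a character $\chi\colon G_F\to\langle\zeta\rangle$ of order $\ell$, let $L_\chi/K$ be the extension it cuts out, and let $\sigma$ be the generator of $\Gal(L_\chi/K)$ with $\chi(\sigma)=\zeta$. Then
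\[C_\chi=(\sigma-1)\Cl(L_\chi)[\ell^\infty]\]
is the part of the $\ell$-class group not accounted for by genus theory. It is an $\cO[\Theta]$-module, with $\zeta$ acting as $\sigma$.

For a finite $\cO[\Theta]$-module $H$, the group $\Alt(H)$ will turn out to consist of the alternating, $\sigma$-invariant, $\Theta$-equivariant pairings $H\times H\to\mu_{\ell^\infty}(K)$ that have $(w/\pi)H$ in their kernel. It is trivial if $w=1$.

\begin{thm}\label{thm:class}
There is a unique probability measure $\mu$ on the isomorphism classes of finite $\cO[\Theta]$-modules such that
\begin{equation}\label{eq:class}
\sum_G\mu(G)\,\#\Sur(G,H)=\frac{\#\Alt(H)}{\prod_{v\mid\infty}\#H^{\Theta_v}}
\end{equation}
for every finite $\cO[\Theta]$-module $H$, where $\Theta_v$ is a decomposition group at the place $v$ of $F$. When the characters of order $\ell$ are ordered by the norm of their conductor, those with $C_\chi\cong G$ have density $\mu(G)$.
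\end{thm}

For $K=F=\Q$ this is due to Koymans and Pagano \cite{KP22} under GRH, and for $K=F$ with $w=1$ it is due to Smith \cite{SmiI,SmiII}. For certain cyclotomic base fields, Gerth \cite{Ger90} had studied the rank of $C_\chi$. Liu \cite{Liu24} and Koymans--Liu \cite{KL25} consider the bad parts of class groups of more general abelian extensions of $\Q$.

The right hand side of \eqref{eq:class} has the shape conjectured at good primes by Lipnowski, Sawin and Tsimerman \cite{LST} and by Sawin and Wood \cite{SW}, except that the pairings are killed by $w/\pi$ rather than by $w$. We prove nothing about good primes.

\subsection{Layout of the paper}

Section \ref{sec:notation} contains our conventions and some algebra. In Section \ref{sec:form}, we construct one Hermitian matrix over a group ring whose specializations present the Selmer groups of all twists in $\cF(X)$. It plays the role that the organizing modules of Mazur and Rubin \cite{MR05} play in Iwasawa theory.

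Section \ref{sec:sums} estimates character sums in the entries of this matrix. Two ideas there are Smith's \cite{SmiI}: varying the ramified primes in a grid, and reaching the higher $\pi$-adic digits through bilinear symbols over auxiliary fields. In Section \ref{sec:random}, we study the resulting random matrices by a moment calculation modeled on those of Heath-Brown \cite{HB94} and Wood \cite{Woo17}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:class} in Section \ref{sec:class}.

\section{Notation and algebraic preliminaries}\label{sec:notation}

\subsection{Conventions}

We assume from now on that $T$ is admissible, and we fix $n$. Implied constants, and the small positive constants $\delta$, may depend on the data of Notation \ref{not:main}, on $n$, and on any fixed finite module under discussion. They never depend on $X$. We identify $\mu_{\ell^\infty}$ with $\Q_\ell/\Z_\ell$ as a group. For a prime $q\notin S$, we choose a Frobenius element $\sigma_q\in G_q$ and an element $\tau_q\in G_q$ generating tame inertia. Our reference for local and global duality is \cite{NSW}.

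Let $\Lambda_0\subseteq R$ be the image of $\cO[G_F]$. Let $\Omega=\Lambda_0/\fj$ be its image in $\End(U/\pi U)$. The involution satisfies $\pi^*=-\pi$ and $g^*=\kappa(g)g^{-1}$, where $\kappa$ is the cyclotomic character. We write $R_k=R/\pi^kR$ for $k\ge1$, and $R_0=\Lambda_0+\pi R$.

\begin{lem}\label{lem:ring}
The ring $\Omega$ is semisimple, its simple modules are the residual modules, and $\fj=\Lambda_0\cap\pi R$ is the radical of $\Lambda_0$. For a residual module $\Sigma$, restriction from $H^1(G_F,\Sigma)$ to $\Hom(G_{F_1},\Sigma)$ is injective.
\end{lem}

\begin{proof}
Admissibility makes $U/\pi U$ semisimple, and $\fj$ is topologically nilpotent. So $\Omega$ is as claimed and $\fj$ is the radical. Let $\mathfrak{i}\subseteq\fj$ be the ideal generated by $\pi$ and by $g-1$ for $g\in G_{F_1}$. Then $\Lambda_0/\mathfrak{i}$ is a quotient of $\F_\ell[\Delta]$ with no extensions between its simple modules, so $\mathfrak{i}=\fj$. Hence $\fj\subseteq\pi R$, while $\pi R$ kills $U/\pi U$. The last claim holds because $\F_\ell$ is a residual module, so that $H^1(\Delta,\Sigma)=0$.
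\end{proof}

\subsection{Forms}

Let $\Lambda$ be an $\cO$-algebra, finitely generated as an $\cO$-module, with an involution extending conjugation. By a \emph{projective} we mean a finitely generated projective right $\Lambda$-module $P$. For a left module $M$ we write $P(M)=P\otimes_\Lambda M$. The \emph{span} of $v\in P(M)$ is the least submodule $N$ with $v\in P(N)$.

A \emph{form} on $P\times P'$ is a biadditive map $b$ to $\Lambda$ satisfying $b(xa,ya')=a^*b(x,y)a'$. We put $b^*(y,x)=b(x,y)^*$, and we call $b$ Hermitian if $b^*=b$. We also regard $b$ as a map from $P'$ to the dual projective $P^*$. For finite $M$, the group $P^*(M)$ is the Pontryagin dual of $P(M^\vee)$, so $b$ gives a pairing $\langle u,bv\rangle$ on $P(M^\vee)\times P'(M)$.

\begin{lem}\label{lem:forms}
Let $d\colon P\to P'$ be a map of projectives, and let $Z(M)$ be the kernel of $d$ on $P(M)$. Any family of pairings $Z(M^\vee)\times Z(M)\to\Q/\Z$ that is natural in the finite module $M$ is induced by a form on $P$. A form induces the zero family if and only if it can be written as $b_1(x,dy)+b_2(dx,y)$.
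\end{lem}

\begin{proof}
We have $Z(M)=\Hom(Y,M)$, where $Y$ is the cokernel of the transpose of $d$. Make $Y$ a right module using the involution. Then $Z(M^\vee)$ is dual to $Y\otimes_\Lambda M$. By Yoneda's lemma, applied to the finite quotients of $Y$, natural families correspond to elements of $Y\otimes_\Lambda Y$. Both claims now follow from the right exactness of the tensor product.
\end{proof}

\begin{lem}\label{lem:lift}
Let $Q$ be a projective with a perfect skew-Hermitian form, and let $\mathfrak{a}$ be a $*$-stable ideal in the radical of $\Lambda$. Any Lagrangian direct summand of $Q/Q\mathfrak{a}$ lifts to one of a pair of complementary Lagrangians of $Q$.
\end{lem}

\begin{proof}
Since $2$ is invertible, the given summand has a Lagrangian complement. The two are the eigenspaces of a skew-adjoint operator of square $1$. Lift it to a skew-adjoint operator $s$ on $Q$, and take the eigenspaces of $s(s^2)^{-1/2}$.
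\end{proof}

\subsection{Minimal complexes}

Let $\Pi$ be a profinite group whose cohomology with finite $\ell$-primary coefficients is finite in each degree, and fix a continuous homomorphism $\Pi\to\Lambda^\times$. There is a complex of projectives
\[C^0\xrightarrow{\ d\ }C^1\xrightarrow{\ d\ }C^2\to\cdots\]
whose differentials vanish modulo the radical, such that $C^\bullet(M)$ computes $H^\bullet(\Pi,M)$ as a $\delta$-functor on torsion $\Lambda$-modules. To obtain it, take a projective resolution of $\Z_\ell$ over $\Z_\ell[[\Pi]]$, extend scalars to $\Lambda$, remove a maximal contractible summand, and dualize. We call it the \emph{minimal complex}. Restriction and inflation are induced by chain maps, and $C^i(M)=H^i(\Pi,M)$ when the radical kills $M$. The words cocycle and coboundary will refer to these complexes.

By Nakayama's lemma, a map of projectives is split injective, or bijective, if it is injective, or bijective, on every simple module. We use this without comment.

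\section{A Hermitian presentation of the Selmer groups}\label{sec:form}

By Lemma \ref{lem:ring} and the Chebotarev density theorem, we may enlarge $S$ so that
\begin{equation}\label{eq:large}
H^1(G_{F,S},\Sigma)\longrightarrow\bigoplus_{v\in S}H^1(G_v,\Sigma)\quad\text{is injective for all residual }\Sigma.
\end{equation}
We assume \eqref{eq:large} until the end of Section \ref{sec:proof}, where we remove it.

\begin{notat}
Take $\cP$ to be the set of primes outside $S$ that ramify in some member of $\cF(X)$. Their norms are $1$ modulo $\ell$. Put $\Pi=G_{F,S\cup\cP}$, and let $\Gamma$ and $\Gamma_v$ be the maximal elementary abelian $\ell$-quotients of $\Pi$ and $G_v$. We consider the group rings
\[\Lambda=\Lambda_0[\Gamma],\qquad\Lambda_v=\Lambda_0[\Gamma_v],\qquad\Lambda_S=\Lambda_0\Big[\prod_{v\in S}\Gamma_v\Big],\]
with $[\gamma]^*=[\gamma]^{-1}$. Each has semisimple quotient $\Omega$. The groups $\Pi$ and $G_v$ map to $\Lambda^\times$ and $\Lambda_v^\times$ by $g\mapsto g[g]$. Take $C^\bullet$ and $C_v^\bullet$ to be the corresponding minimal complexes over $\Lambda$ and $\Lambda_v$, and put $Q_v=C^1_v$.

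A character $\chi\in\cF(X)$ defines a map $\chi\colon\Lambda\to\Lambda_0$ of rings with involution. It sends the radical into $\fj$, and the pullback of a module $M$ along it is the twist $M^\chi$. We suppress extensions of scalars from the notation.
\end{notat}

\subsection{The local complexes}

By Lemma \ref{lem:forms}, the local Tate pairing on cocycles is induced by a form $\omega_v$ on $Q_v$. The cup product is antisymmetric, so we may replace $\omega_v$ by $(\omega_v-\omega_v^*)/2$ and assume that it is skew-Hermitian. It is perfect by local duality for the residual modules.

Put $Q_S=\bigoplus_{v\in S}Q_v$, a projective over $\Lambda_S$. By Poitou--Tate duality, the image of $H^1(G_{F,S},\Omega)$ in $Q_S(\Omega)$ is Lagrangian. We use Lemma \ref{lem:lift} to fix a decomposition $Q_S=Q_S^+\oplus Q_S^-$ into Lagrangians with $Q_S^+$ lifting this image. None of this depends on $X$.

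\begin{lem}\label{lem:local}
For $q\in\cP$, there is a decomposition $Q_q=Q_q^+\oplus Q_q^-$ into Lagrangians over $\Lambda_q$ with the following properties.
\begin{enumerate}
\item If $\tau_q$ acts trivially on $M$, then $Q_q^-(M)$ is the set of cocycles with unramified class.
\item The map $d\colon C_q^0\to Q_q$ has components $([\tau_q]-1)\theta$ and $d^-$, where $\theta\colon C_q^0\to Q_q^+$ is an isomorphism.
\item We have $\#Q_q^+(M)=\#Q_q^+(M^\vee)$ for every finite $M$. If $q$ splits completely in $F_1$, then $Q_q^+$ is free of rank one.
\end{enumerate}
\end{lem}

\begin{proof}
Work first modulo $[\tau_q]-1$. The minimal complex of the unramified quotient of $G_q$ lies in degrees $0$ and $1$. Its inflation map to $C_q^\bullet$ is bijective in degree $0$ and split injective in degree $1$. The image in degree $1$ is therefore a summand with property (1). It is Lagrangian, since the unramified classes of $M$ and $M^\vee$ are orthogonal complements. Lift it by Lemma \ref{lem:lift}.

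Coboundaries have unramified class, so the first component of $d$ is of the form $([\tau_q]-1)\theta$. Take $\Sigma$ residual, take a character $\psi\colon\Gamma_q\to\F_\ell$ with $\psi(\tau_q)=1$, and let $\Gamma_q$ act on $\Sigma[\epsilon]/\epsilon^2$ by $1+\epsilon\psi$. The connecting map for this extension of $\Sigma$ by itself is cup product with $\psi$, up to sign. Hence $\theta$ induces, up to sign, the map
\[H^0(G_q,\Sigma)\xrightarrow{\ \psi\,\cup\ }H^1(G_q,\Sigma)/H^1_{\mathrm{ur}}(G_q,\Sigma),\]
which is bijective. This gives (2). Part (3) follows, since $\Sigma$ and $\Sigma^\vee$ have equally many invariants when $\Nm q\equiv1\pmod\ell$.
\end{proof}

We identify $Q^-$ with $(Q^+)^*$ using $\omega$, both at $S$ and at each $q$. If $\chi$ ramifies at $q$, put
\begin{equation}\label{eq:D}
D_q(\chi)=\frac{\chi(d^-\theta^{-1})}{\chi(\tau_q)-1}.
\end{equation}
Since $\fj\subseteq\pi R$, this is a form on $Q_q^+$ with values in $R$. It depends only on the restriction of $\chi$ to $G_q$.

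\begin{lem}\label{lem:D}
The form $D_q(\chi)$ is Hermitian, and its graph in $Q_q(A^\chi)$ is the group of coboundaries. Suppose $q$ splits completely in $F_1$, and $N$ is an $R_0$-submodule of an $R$-module that is stable under $D_q(\chi)$. Then $N$ is stable under $\delta_{\sigma_q}$.
\end{lem}

\begin{proof}
The graph is the image of $\chi(d)/\pi$. It is isotropic because coboundaries pair trivially and $R$ is torsion-free. On the divisible module $A$, the maps $\chi(d)/\pi$ and $\chi(d)$ have the same image.

If $q$ splits completely, then $G_q$ acts through its maximal pro-$\ell$ quotient, which is minimally generated by $\tau_q$ and $\sigma_q$. In suitable bases, $d\colon C_q^0\to Q_q$ then has entries $[\tau_q]-1$ and $\sigma_q[\sigma_q]-1$. The hypothesis says that $\chi(d)/\pi$ maps $C_q^0(N)$ into $Q_q(N)$. So $N$ is stable under $(\chi(\sigma_q)\sigma_q-1)/\pi$, and hence under $\delta_{\sigma_q}$.
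\end{proof}

\subsection{The global form}

Put $Q^\pm=Q_S^\pm\oplus\bigoplus_{q\in\cP}Q_q^\pm$, considered over $\Lambda$.

\begin{prop}\label{prop:B}
There is a Hermitian form $B\colon Q^+\to Q^-$ and an identification $C^1=Q^+$ with the following property. For any torsion $\Lambda$-module $M$, an element $y\in Q^+(M)$ is a global cocycle if and only if $y+By$ is a cocycle at every place of $S\cup\cP$. In that case, $y+By$ is the restriction of $y$.
\end{prop}

\begin{proof}
Let $\iota\colon C^\bullet\to\bigoplus_vC_v^\bullet$ be the restriction map, and take $\Sigma$ residual. A class in $H^1(\Pi,\Sigma)$ with image in $Q^-(\Sigma)$ is unramified outside $S$. Its image at $S$ then lies in both $Q_S^+(\Sigma)$ and $Q_S^-(\Sigma)$, so it is zero by \eqref{eq:large}. Applying this to $\Sigma^\vee$ and taking orthogonal complements, we find that $H^1(\Pi,\Sigma)$ also surjects onto $Q^+(\Sigma)$. So $\iota$ identifies $C^1$ with the graph of a map $B_0\colon Q^+\to Q^-$. By \eqref{eq:large} and Poitou--Tate duality, $\iota$ is split injective on $C^2$.

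The restriction of $\sum_v\omega_v$ to this graph is $B_0-B_0^*$. By global reciprocity, it induces the zero pairing on cocycles. Lemma \ref{lem:forms} and antisymmetrization give a map $b\colon C^2\to Q^-$ with
\[B_0-B_0^*=bd-(bd)^*.\]
Then $B=B_0-bd$ is Hermitian, and it agrees with $B_0$ on cocycles. Writing $d_{\mathrm{loc}}$ for the sum of the local differentials, we have
\[d_{\mathrm{loc}}(y+By)=(\iota-d_{\mathrm{loc}}b)(dy).\]
Since $d_{\mathrm{loc}}$ vanishes modulo the radical, the map $\iota-d_{\mathrm{loc}}b$ is split injective. The proposition follows.
\end{proof}

\subsection{The form attached to a twist}

\begin{ctn}\label{ctn:h}
For each $q\in\cP$, choose an isomorphism $Q_q^+\cong\widetilde P_q\otimes_{\Lambda_0}\Lambda_q$. Here $\widetilde P_q$ is a projective over $\Lambda_0$ that depends only on the conjugacy class of $\sigma_q$ in $\Delta$, and it equals $\Lambda_0$ if that class is trivial. Choose $P_S$ for $Q_S^+$ in the same way. Each block $B_{qp}$ of $B$ is then a combination of elements of $\Gamma$ whose coefficients are forms over $\Lambda_0$.

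Given $\chi\in\cF(X)$, put $\widetilde P=P_S\oplus\bigoplus_q\widetilde P_q$, with the sum over the primes of $\cP$ where $\chi$ ramifies. This carries the $R$-valued Hermitian form
\[\widetilde h_\chi=\chi(B)-\bigoplus_qD_q(\chi).\]
Suppose one of these primes, $q_0$, splits completely in $F_1$. Let $e\in\Lambda_0$ be an idempotent lifting the central idempotent of $\Omega$ that belongs to the trivial module. Put $P_{q_0}=(1-e)\Lambda_0$, and put $P_q=\widetilde P_q$ for $q\ne q_0$. We define
\[P=P_S\oplus P',\qquad P'=\bigoplus_qP_q,\]
and we take $h_\chi$ to be the restriction of $\widetilde h_\chi$ to $P$.
\end{ctn}

We regard $Q_S$ as a projective over $R$ using the fixed characters $\chi_v$.

\begin{defn}
Let $h$ be a Hermitian form on $P$ with values in $R$ or a quotient of $R$. A \emph{solution} of $h$ in a module $M$ is an element $v\in P(M)$ such that $hv$ has no component in $P'^*(M)$. Its \emph{boundary value} is $v_S+hv\in Q_S(M)$.

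A \emph{marked module} is a finite $R_n$-module $N$ together with an element $z\in Q_S(N)$. On $R_n$-modules, the functor of solutions is represented by a finite module $Y(h)$. We mark it with the boundary value of the universal solution.
\end{defn}

Take $\widetilde W\subseteq Q_S(A)$ to be the group of cocycles with class in $\prod_{v\in S}W_v$. It is divisible.

\begin{prop}\label{prop:selmer}
The $\cE$-module $\Sel A^\chi$ is isomorphic to the module of solutions of $h_\chi$ in $A$ with boundary value in $\widetilde W$. In particular, $(\Sel A^\chi)[\pi^n]$ is determined by the marked module $Y(h_\chi)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:B} and Lemmas \ref{lem:local} and \ref{lem:D}, the cocycles representing Selmer classes are the $v\in\widetilde P(A)$ satisfying
\begin{equation}\label{eq:selmer}
\widetilde h_\chi v=z^-\quad\text{for some }z^-\in Q_S^-(A)\text{ with }v_S+z^-\in\widetilde W.
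\end{equation}
The coboundaries form the image of the map $\gamma=\chi(d)/\pi\colon C^0\to\widetilde P$, which is defined over $R$. The component of $\gamma$ at $q_0$ is a unit multiple of $\chi(\theta\iota)$. For residual $\Sigma$, the group $C^0(\Sigma)$ is $\Sigma$ if $\Sigma$ is trivial and zero otherwise. So this component maps $C^0$ isomorphically onto $\widetilde P_{q_0}/P_{q_0}$, and $\widetilde P=P\oplus\gamma C^0$ over $R$. Each Selmer class thus has a unique representative in $P(A)$.

It remains to show that \eqref{eq:selmer} holds as soon as $\widetilde h_\chi v-z^-$ vanishes in $P^*(A)$. Take $f\in C^0(T^\vee)$. Then $\gamma f$ is a solution of $\widetilde h_\chi$, and $\pi$ times its boundary value is a coboundary. As $\widetilde h_\chi$ is Hermitian, $\langle\gamma f,\widetilde h_\chi v-z^-\rangle$ is, up to sign, the pairing of this boundary value with $v_S+z^-$. This is a functional on $\widetilde W$ that is killed by $\pi$, so it is zero.
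\end{proof}

For a finite $R$-module $N$, we have
\begin{equation}\label{eq:nu}
\nu(N):=\frac{\#P'(N)}{\#P(N^\vee)}=\prod_{v\in S}\frac1{\#C_v^0(N)}.
\end{equation}
Indeed, both sides are multiplicative in exact sequences of $\Lambda_0$-modules. For residual $\Sigma$, Lemma \ref{lem:local}(3) and \eqref{eq:large} show that the left side equals
\[\frac{\#H^0(G_F,\Sigma^\vee)}{\#H^0(G_F,\Sigma)\cdot\#H^1(G_{F,S},\Sigma^\vee)}.\]
So \eqref{eq:nu} is the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} for $\Sigma$ with the zero local conditions on $S$. In particular, $\nu$ does not depend on $\chi$.

\section{Character sums over grids}\label{sec:sums}

\subsection{Typical twists}

A \emph{marked prime} is a prime $q\notin S$ of norm $1$ modulo $\ell$, together with a nontrivial element of $\langle\zeta\rangle$. The marked primes of $\chi$ are the pairs $(q,\chi(\tau_q))$ with $q\notin S$ ramified. Local duality attaches to each marked prime a character of $H^1(G_{F,S},\mu_\ell)$. By Poitou--Tate duality and \eqref{eq:large}, a collection of distinct primes with markings comes from a character with restrictions $(\chi_v)_{v\in S}$ exactly when the product of the attached characters has a certain fixed value, and that character is then unique.

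Put $a=(\ell-1)/[F(\mu_\ell):F]$, so that $a\ge1$.

\begin{lem}\label{lem:count}
We have $\#\cF(X)\sim cX(\log X)^{a-1}$ for some $c>0$. Let $s\colon\Delta\to\{\pm1\}$ be a class function that is not identically $1$ on $\Gal(F_1/F(\mu_\ell))$. Then the average over $\cF(X)$ of $\prod_qs(\sigma_q)$, with the product over the marked primes of $\chi$, tends to $0$.
\end{lem}

\begin{proof}
Detect the condition above by averaging over $\alpha\in H^1(G_{F,S},\mu_\ell)$. The term for $\alpha$ is the sum of a multiplicative function on squarefree ideals. Its value at $q$ is $(\ell-1)s(\sigma_q)$ if $q$ splits completely in $F(\mu_\ell,\alpha^{1/\ell})$, is $-s(\sigma_q)$ at the other primes that split completely in $F(\mu_\ell)$, and is $0$ otherwise. The mean of these values is less than $a$ unless $\alpha$ and $s$ are both trivial, when it equals $a$. Both claims follow by the Selberg--Delange method \cite[Chapter II.5]{Ten}.
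\end{proof}

\begin{defn}\label{def:typical}
Fix a finite Galois extension $F_2/F$, unramified outside $S$ and containing $F_1$, such that $\delta_g$ modulo $\pi R$ depends only on the image of $g$ in $\Gal(F_2/F_1)$. Put $\cL=\log\log X$. We call a prime \emph{large} if its norm exceeds $\exp(\cL^3)$, and \emph{small} otherwise. Divide the norms of large primes into intervals whose endpoints have ratio $1+\cL^{-2}$.

A \emph{cell} is the set of large marked primes with a given marking, a given attached character, a given Frobenius class in $\Gal(F_2/F)$, and norm in a given interval. If the large primes of $\chi$ lie in distinct intervals, its \emph{grid} is the set of characters obtained by replacing each of them with any member of its cell.

For a small constant $c_0>0$, we call $\chi\in\cF(X)$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(a)] It has at most $\cL^{1/2}$ small primes and at most $\cL^{5/4}$ large primes.
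\item[(b)] Its large primes lie in distinct intervals, and its grid lies in $\cF(X)$. Each of its cells has at least $Z/(\log X)^3$ elements, where $Z$ is the upper end of the interval of the cell.
\item[(c)] Each conjugacy class of $\Gal(F_2/F)$ contained in $\Gal(F_2/F_1)$ is the Frobenius class of at least $c_0\cL$ of its large primes.
\item[(d)] For residual $\Sigma$, each nonzero class in $H^1(G_F,\Sigma)$ that is unramified outside $S$ and the small primes of $\chi$ is nonzero at two or more large primes of $\chi$ that split completely in $F_1$.
\end{enumerate}
The first three conditions depend only on the grid, and we call a grid typical if it satisfies them.
\end{defn}

\begin{lem}\label{lem:typical}
The proportion of typical characters in $\cF(X)$ tends to $1$.
\end{lem}

\begin{proof}
We use the standard bound
\begin{equation}\label{eq:sieve}
\sum_{\Nm\mathfrak n\le X}f(\mathfrak n)\ll\frac X{\log X}\prod_{\Nm q\le X}\Big(1+\frac{f(q)}{\Nm q}\Big),
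\end{equation}
valid for nonnegative multiplicative functions on squarefree ideals that are bounded at primes \cite[Theorem III.3.5]{Ten}. As $a\ge1$, it shows that the proportion of $\chi$ ramified at a given prime $q$ is $O(1/\Nm q)$, and that the proportion ramified at two given primes $p,q$ is $O(1/\Nm pq)$.

Markov's inequality now gives (a). The proportion of $\chi$ with two primes in one interval is $O(\cL^{-1})$. There are $O(\cL^2\log X)$ cells, so the proportion meeting a cell with too few elements also tends to $0$. The norms of the conductors in a grid satisfying (a) agree up to a factor $1+O(\cL^{-3/4})$. With Lemma \ref{lem:count}, this gives (b).

Next, fix the set $\mathfrak m$ of small marked primes, subject to (a). Let $\mathcal Z$ be a set of large primes of norm at most $X$ that split completely in $F_1$, with $\sum_{q\in\mathcal Z}1/\Nm q\ge c\cL$. Apply \eqref{eq:sieve} with each prime in $\mathcal Z$ weighted by $1/2$. We find that the proportion of $\chi$ with small part $\mathfrak m$ and fewer than $c\cL/2$ primes in $\mathcal Z$ is $O(e^{-c\cL/2}/\Nm\mathfrak m)$. The sum of $1/\Nm\mathfrak m$ is $\cL^{O(1)}$, so (c) follows from the Chebotarev density theorem.

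For each $\mathfrak m$, there are $\exp(O(\cL^{1/2}))$ classes to consider in (d). By Lemma \ref{lem:ring}, composing one of them with a suitable functional gives a nontrivial character $\xi$ of $G_{F_1}$, with conductor of norm at most $\exp(O(\cL^4))$. The bound $|L(1+1/\log X,\xi)|\le\cL^{O(1)}$ gives
\[\sum_{\Nm\mathfrak q\le X}\frac{1-\operatorname{Re}\xi(\mathfrak q)}{\Nm\mathfrak q}\ge\cL-O(\log\cL).\]
So the previous paragraph applies to the large split primes at which the class is nonzero. A union bound gives (d).
\end{proof}

\begin{notat}\label{not:grid}
Write a typical grid as a product of cells, $\cG=\prod_{i\in I}X_i$. Choose $i_0\in I$ whose primes split completely in $F_1$, and take $q_0$ from $X_{i_0}$ in Construction \ref{ctn:h}. Let $J$ be the set of the remaining indices whose primes split completely in $F_1$. The forms $h_\chi$ for $\chi\in\cG$ are then all defined on the same projective
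\[P=P_{\mathrm{sm}}\oplus\bigoplus_{i\in I}P_i,\]
where $P_{\mathrm{sm}}$ collects $P_S$ and the terms for the small primes. We have $P_i=\Lambda_0$ for $i\in J$.

Replacing $p$ by $p'$ in one coordinate multiplies $\chi$ by a character $\psi_{p,p'}$ of $\Gamma$ that depends only on $p$ and $p'$. If $p\neq p'$, it is ramified at exactly these two primes.
\end{notat}

\subsection{A bilinear estimate}

The following is a form of Smith's bilinear equidistribution of symbols \cite{SmiI}. The use of H\"older's inequality in its proof is as in \cite{FIMR}.

\begin{prop}\label{prop:bilinear}
Take a typical grid, take $0\le k<n$, and take distinct indices $i,j,l_1,\dots,l_k$ such that the intervals for the $l_t$ lie below those for $i$ and $j$. Choose $p_t\ne p_t'$ in each $X_{l_t}$. Let $E/F$ be the extension cut out by the characters $\psi_{p_t,p_t'}$, and let $\Phi$ be its Galois group.

Let $\lambda$ be a nontrivial complex character of the group of $\Omega[\Phi]$-valued forms on $\widetilde P_i\times\widetilde P_j$. If $\alpha_q$ and $\alpha'_p$ are bounded by $1$ and supported on primes that split completely in $E$, then
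\[\mathop{\EE}_{q\in X_i,\ p\in X_j}\alpha_q\alpha'_p\,\lambda(B_{qp})\ll\exp(-\delta\cL^3).\]
\end{prop}

\begin{proof}
Let $Z_i$ and $Z_j$ be the upper ends of the two intervals. Since $B$ is Hermitian, we may assume $Z_j\le Z_i$. Let $M$ be the $\Omega[\Phi]$-module representing the functor $\widetilde P_j$, and let $v\in\widetilde P_j(M)$ be the universal element. Then $v$ spans $M$, and $\lambda(b)=\ee\langle u,bv\rangle$ for some nonzero $u\in\widetilde P_i(M^\vee)$.

For $p\in X_j$ split in $E$, let $y_p\in Q^+(M)$ have component $v$ at $p$ and $0$ elsewhere. Then $y_p+By_p$ is a cocycle at $p$, since the radical of $\Lambda_p$ kills $M$. By Lemma \ref{lem:local}(1), it is also a cocycle at every other prime of $\cP$ unramified in $E$. Its differential at the remaining $\#S+2k$ places takes $O(1)$ values, and we may restrict to those $p$ for which it takes a given value. For two such primes, Proposition \ref{prop:B} shows that $y_p-y_{p'}$ defines a class $\phi_{p,p'}\in H^1(\Pi,M)$.

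If $q\in X_i$ splits in $E$, then $Q_q^-(M)$ is identified with $H^1_{\mathrm{ur}}(G_q,M)=M/(\sigma_q-1)M$. Hence
\[\lambda(B_{qp})/\lambda(B_{qp'})=f_q\big(\phi_{p,p'}(\sigma_q)\big)\]
for a nontrivial $\sigma_q$-invariant character $f_q$ of $M$. We may restrict to those $q$ for which $f_q$ is a given character $f$ and $\sigma_q$ has a given image $\sigma$ in $\Gal(F_1E/F)$. Let $E'$ be the fixed field of $\sigma$. Then $f\circ\phi_{p,p'}$ is a character of $G_{E'}$, and $\sigma_q$ is a Frobenius element for a prime $\mathfrak q$ of $E'$ with the same norm as $q$.

We claim this character is nontrivial for $p\ne p'$. The image $M_1=\phi_{p,p'}(G_{F_1E})$ is Galois stable. As $\Gal(F_1E/F)=\Delta\times\Phi$, it is an $\Omega[\Phi]$-submodule. Modulo $M_1$, the class is unramified at $p$, so $v$ lies in $\widetilde P_j(M_1)$. Thus $M_1=M$, giving the claim.

Fixing $p'$, we obtain distinct Hecke characters $\xi_p$ of $E'$. The degree of $E'$ is bounded, while its discriminant and the norms of the conductors of the $\xi_p$ are $Z_j^{O(1)}$. The convexity bound \cite[Chapter 5]{IK} gives a constant $C$ such that
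\[\sum_{\mathfrak n}\xi_{p}(\mathfrak n)\overline{\xi_{p''}(\mathfrak n)}\,e^{-\Nm\mathfrak n/Z}\ll Z_j^{C}Z^{1/2}\qquad(p\ne p'').\]
For $p=p''$ the sum is $O(Z(\log Z)^C)$. By duality,
\[\sum_p\Big|\sum_{\Nm\mathfrak n\le Z}b_{\mathfrak n}\xi_p(\mathfrak n)\Big|^2\ll\big(Z(\log Z)^C+Z_j^{C+1}Z^{1/2}\big)\sum_{\mathfrak n}|b_{\mathfrak n}|^2\]
for any coefficients $b_{\mathfrak n}$. Put $s_p=\sum_q\alpha_q\xi_p(\mathfrak q)$, take an integer $m\ge2C+2$, and apply this to $s_p^m$ with $Z=Z_i^m$. We get $\sum_p|s_p|^{2m}\ll Z_i^{2m}(\log X)^C$. By H\"older's inequality,
\[\sum_p|s_p|\ll Z_iZ_j^{1-1/2m}(\log X)^C.\]
The result follows from Definition \ref{def:typical}(b) and the bound $Z_j\ge\exp(\cL^3)$.
\end{proof}

\subsection{The first digit}

Write $\overline h$ for the reduction of a form $h$ to $R_1$. By Lemma \ref{lem:ring}, $\Omega$ is a subring of $R_1$. Take $\cY$ to be the group of $\Omega$-valued Hermitian forms on $P$ that are supported on the blocks $(i,j)$ with $i\ne j$ in $I$.

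\begin{prop}\label{prop:first}
Let $\cG$ be a typical grid. There are subgroups $\cY_\chi\subseteq\cY$ of index $O(1)$, for $\chi\in\cG$, with the following property. If $\chi$ is uniform in $\cG$ and $\eta$ is then uniform in $\cY_\chi$, the distributions of $\overline h_\chi$ and $\overline h_\chi+\eta$ have total variation distance $o(1)$, uniformly in $\cG$.
\end{prop}

\begin{proof}
Write $\overline B$ for the reduction of $B$ to $\Omega$. This is the reduction of $\chi(B)$ for every $\chi$. Viewed as a class in $H^1(\Pi,\F_\ell)$, the character $\chi$ is a vector $y\in\widetilde P(\F_\ell)$, and its restriction to $G_q$ is $y_q+(\overline By)_q$. The coordinate $y_q$ is nonzero and is determined by the marking of $q$. The coordinates at $S$ and at the small primes are constant on $\cG$.

Give each $q\in X_i$ a label recording $y_q$, the block $\overline B_{qq}$, the blocks of $\overline B$ between $q$ and $P_{\mathrm{sm}}$, and the function that gives $\overline D_q(\chi)$ in terms of $(\overline By)_q$. Define $\widetilde\cY$ like $\cY$, but for $\widetilde P$, and let $b(\chi)\in\widetilde\cY$ consist of the blocks of $\overline B$ between distinct large primes of $\chi$. Then $\overline h_\chi$ is a function of the labels and of $b(\chi)$. If $\eta\in\widetilde\cY$ satisfies $\eta y=0$, then adding $\eta$ to $b(\chi)$ changes this function by the restriction of $\eta$ to $P$. Take $\cY_\chi$ to be the group of these restrictions.

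Any member of $\cY$ extends to an $\Omega$-valued Hermitian form on $\bigoplus_{i\in I}\widetilde P_i$ that kills $(y_i)_{i\in I}$, in exactly one way. The extension lies in $\widetilde\cY$ provided that its $(i_0,i_0)$ block vanishes. So $\cY_\chi$ has index at most $\#\Omega$.

Fix the labels of all coordinates and a nontrivial character of $\widetilde\cY$. The character is nontrivial on some block $(i,j)$. Fixing the other coordinates and applying Proposition \ref{prop:bilinear} with $k=0$, we see that its sum over the $\chi$ with these labels is $O(\exp(-\delta\cL^3)\#\cG)$. There are only $\exp(O(\cL^{5/2}))$ choices of labels and character. So, up to an error $o(1)$ in total variation, $b(\chi)$ is uniform and independent of the labels. This gives the proposition.
\end{proof}

\subsection{The higher digits}

\begin{defn}
Take $1\le k<n$, and let $\Psi$ be a character of the group of $R_{k+1}$-valued Hermitian forms on $P$. We call $\Psi$ \emph{separated} if there are indices $i,j,l_1,\dots,l_k\in J$, ordered as in Proposition \ref{prop:bilinear}, such that
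\begin{enumerate}
\item $\Psi$ is trivial on the multiples of $\pi^k$ supported in the union of the rows and columns $l_1,\dots,l_k$, and
\item $\Psi$ is nontrivial on the form with entries $\pi^k$ at $(i,j)$, $(-\pi)^k$ at $(j,i)$, and $0$ elsewhere.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:higher}
If $\cG$ is a typical grid and $\Psi$ is separated, then
\[\mathop{\EE}_{\chi\in\cG}\Psi(h_\chi)\ll\exp(-\delta\cL^3).\]
\end{prop}

\begin{proof}
Fix all coordinates other than $q\in X_i$, $p\in X_j$ and $p_t\in X_{l_t}$. Choose reference primes $p_t^\circ\in X_{l_t}$, and divide the remaining product into $O(1)$ pieces according to the values of the $\psi_{p_t^\circ,p_t}$ at $\sigma_p$ and $\sigma_q$. Let $f$ equal $\Psi(h_\chi)$ on one piece and $0$ elsewhere.

Apply the Cauchy--Schwarz inequality in each of the $k+2$ variables. This bounds $|\EE f|^{2^{k+2}}$ by the average, over all cubes
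\[\{q,q'\}\times\{p,p'\}\times\prod_t\{p_t,p_t'\},\]
of the product of the values of $f$ at the vertices, with alternate vertices conjugated. Cubes with some $p_t=p_t'$ contribute acceptably. Otherwise, put $\psi_t=\psi_{p_t,p_t'}$ and define $E$ as in Proposition \ref{prop:bilinear}. The product vanishes unless all vertices lie in the piece. For fixed $p_t,p_t'$, this is a separate condition on each of $p,p',q,q'$, and it forces them to split completely in $E$. When it holds, the product is $\Psi$ evaluated on the alternating sum of the $h_\chi$ over the cube.

Given $m$ characters $\psi'_1,\dots,\psi'_m$ of $\Gamma$, the $m$-fold difference of $\chi(\gamma)$ along them is
\begin{equation}\label{eq:diff}
\chi(\gamma)\prod_{t\le m}(\psi_t'(\gamma)-1)\in\pi^m\cO.
\end{equation}
We apply this to each block of $\chi(B)$, first taking differences in the varying coordinates that do not index the block. If at most one of its indices varies, the result is divisible by $\pi^{k+1}$. If two distinct indices vary and one of them is an $l_t$, the result is divisible by $\pi^k$ and is killed by $\Psi$.

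The terms $D_r(\chi)$ are handled in the same way, with one factor of $\pi$ lost to the denominator in \eqref{eq:D}. For a fixed prime $r$, the difference is divisible by $\pi^{k+1}$. For $r\in\{p_t,p_t'\}$, it is divisible by $\pi^k$ and is killed by $\Psi$. For $r\in\{p,p',q,q'\}$, it is zero, because $\psi_1$ is trivial on $G_r$.

Only the blocks $(i,j)$ and $(j,i)$ remain. Modulo $\pi^{k+1}$, the $k$-fold difference \eqref{eq:diff} along $\psi_1,\dots,\psi_k$ does not depend on $\chi$. Also, $\pi^k\fj$ lies in $\pi^{k+1}R$. So the product over the cube is
\[\lambda(B_{qp})\,\overline{\lambda(B_{qp'})}\,\overline{\lambda(B_{q'p})}\,\lambda(B_{q'p'})\]
for a character $\lambda$ of $\Omega[\Phi]$. This character is nontrivial by condition (2) and the independence of the $\psi_t$. We now fix everything except $p$ and $q$ and apply Proposition \ref{prop:bilinear}.
\end{proof}

\section{Random Hermitian forms}\label{sec:random}

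\begin{defn}
The \emph{model} attached to a typical character $\chi$ is a uniformly random $R_n$-valued Hermitian form $h$ on $P$ subject to $\overline h\in\overline h_\chi+\cY_\chi$.

Given a marked module $(N,z)$, write $z=z^++z^-$ with $z^\pm\in Q_S^\pm(N)$, and put
\[m(N,z)=\nu(N)\sum_{\beta\in\Alt(N)}\ee\langle\beta z^+,z^-\rangle.\]
\end{defn}

Limits in this section are taken as $X\to\infty$, uniformly over typical $\chi\in\cF(X)$.

\subsection{Moments}

\begin{prop}\label{prop:moments}
Fix a marked module $(M,z)$, and let $h$ be a model.
\begin{enumerate}
\item The expected number of surjections $Y(h)\to(M,z)$ of marked modules tends to $m(M,z)$.
\item Fix $y\in M$ and $t\ge1$, and take $J'\subseteq J$ with $\#J'\ge\#J/3$. With probability tending to $1$, every solution $v$ that spans $M$ has $v_j=y$ for at least $t$ indices $j\in J'$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $\MM=M\oplus M^\vee$ the symmetric evaluation pairing $c$. For $x=(v,u)$ in $P(\MM)$, we have $\langle u,hv\rangle=\frac12c(x,hx)$. The number of solutions in $M$ with boundary value $z$ is therefore
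\begin{equation}\label{eq:fourier}
\frac1{\#P(M^\vee)}\sum_{x:\ v_S=z^+}\ee\Big(\tfrac12c(x,hx)-\langle u_S,z^-\rangle\Big).
\end{equation}
Write $x=(x_{\mathrm{sm}},x_I)$ as in Notation \ref{not:grid}. There are $\exp(O(\cL^{1/2}))$ choices of $x_{\mathrm{sm}}$. Call a set of terms negligible if its contribution to the expectation of \eqref{eq:fourier} is $O(e^{-\delta\cL})$.

For an isotropic $R_0$-submodule $\LL$ of $\MM$ and $i\ne i_0$, Lemma \ref{lem:local}(3) gives
\[\#P_i(\LL)^2\cdot\#P_i(\LL^\perp/\LL)=\#P_i(M^\vee)^2.\]
As $P_i$ is free for $i\in J$, we deduce that
\begin{equation}\label{eq:size}
\prod_{i\in I}\frac{\#P_i(\LL)}{\#P_i(M^\vee)}\ll
\begin{cases}1&\text{if $\LL$ is Lagrangian,}\\ e^{-\delta\cL}&\text{otherwise.}\end{cases}
\end{equation}

We first reduce to Lagrangian spans. The expectation of the term for $x$ vanishes unless the character $\eta\mapsto\ee(\frac12c(x,\eta x))$ is trivial on the preimage of $\cY_\chi$. Its restriction to the preimage of $\cY$ is then one of $O(1)$ characters. Fixing this character prescribes $c(x_i,bx_j)$ for all $i\ne j$ in $I$ and all $R_0$-valued forms $b$ on $P_i\times P_j$. Let $\LL$ be the $R_0$-span of $x_I$. It is already spanned by $O(1)$ coordinates, whose positions and values can be chosen in $\cL^{O(1)}$ ways. Each other coordinate $x_i$ is then determined modulo $P_i(\LL\cap\LL^\perp)$. By \eqref{eq:size}, the terms for which $\LL$ is not Lagrangian are negligible. Using \eqref{eq:size} once more, we may replace the sum in \eqref{eq:fourier} by a sum over the Lagrangian $R_0$-submodules $\LL$ and over all $x$ with $x_i\in P_i(\LL)$ for $i\in I$.

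Now fix $\LL$, $x_{\mathrm{sm}}$ and a value of $h$. The off-diagonal blocks of $h$ have values in $R_0$, so the sum over $x_I$ is a product of quadratic Gauss sums over the groups $P_i(\LL)$. For $j\in J$, the quadratic part of the $j$th sum vanishes exactly when $\LL$ is stable under $h_{jj}$, and $h_{jj}\equiv-D_q(\chi)$ modulo $R_0$ for the corresponding prime $q$ of $\chi$.

Suppose $\LL$ is not an $R$-submodule. Then it is not stable under $\delta_g$ for some $g$, and the same holds for every $g'$ conjugate to $g$ in $\Gal(F_2/F)$. By Lemma \ref{lem:D} and Definition \ref{def:typical}(c), at least $c_0\cL-1$ of the Gauss sums have a nonzero quadratic part. Each of these has absolute value at most $\ell^{-1/2}\#\LL$, so the terms for $\LL$ are negligible.

Suppose $\LL$ is an $R$-submodule. Then the sum over $x_j$ vanishes unless $(hx_{\mathrm{sm}})_j$ lies in $\LL$. By Definition \ref{def:typical}(d) and Proposition \ref{prop:B}, the block of $h$ mapping $P_{\mathrm{sm}}$ to $\bigoplus_{j\in J}P_j^*$ is split injective over $\Omega$, and hence over $R_n$. So only the $x\in P(\LL)$ contribute, and for these we have $c(x,hx)=0$.

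The Lagrangian $R$-submodules of $\MM$ are the modules
\[\LL=\{(v,u):v\in N,\ u|_N=\beta v\},\]
where $N$ is an $R$-submodule of $M$ and $\beta\in\Alt(N)$. For such a module, the sum over $u$ vanishes unless $z$ lies in $Q_S(N)$, and the contribution is then $\nu(N)\,\ee(-\langle\beta z^+,z^-\rangle)$. The expectation of \eqref{eq:fourier} therefore tends to
\[\sum_{N\subseteq M:\ z\in Q_S(N)}m(N,z).\]
Part (1) follows by induction on $\#M$.

For part (2), repeat the argument with the sum restricted to those $v$ having $v_j=y$ for fewer than $t$ indices in $J'$. The reduction to Lagrangian spans is unchanged. If $y$ lies in the projection of $\LL$ to $M$, the restriction leaves a proportion $O(e^{-\delta\cL})$ of the terms for $\LL$. If it does not, the restriction removes none of them. So the expected number of restricted solutions tends to the sum of $m(N,z)$ over those $N$ as above that omit $y$. By part (1), this is also the limit of the expected number of solutions whose span omits $y$, and all of these satisfy the restriction. The expected number of restricted solutions that span $M$ thus tends to $0$. Summing over $z$ gives the result.
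\end{proof}

\subsection{Determining the distribution}

For a simple $R$-module $\Sigma$, let $k_\Sigma$ be its field of endomorphisms and put $q_\Sigma=\#k_\Sigma$. We call $\Sigma$ \emph{symplectic} if there is a nonzero $\beta\in\Alt(\Sigma)$ for which every element of $k_\Sigma$ is self-adjoint. In that case $\#\Alt(\Sigma^j)=q_\Sigma^{j(j+1)/2}$. For any other self-dual $\Sigma$, the exponent is $j(j-1)/2$ or $j^2/2$. A pair of distinct dual modules with multiplicities $j,j'$ contributes $q_\Sigma^{jj'}$. Hence
\begin{equation}\label{eq:alt}
\#\Alt\Big(\bigoplus_\Sigma\Sigma^{j_\Sigma}\Big)\le\prod_\Sigma q_\Sigma^{j_\Sigma^2/2}\prod_{\Sigma\text{ symplectic}}q_\Sigma^{j_\Sigma/2}.
\end{equation}
The \emph{parity} of $\chi$ is the vector of residues $\dim_{k_\Sigma}P(\Sigma)$ modulo $2$, indexed by the symplectic $\Sigma$. It is constant on grids. As in \cite{HB94}, we need it in addition to the moments.

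\begin{lem}\label{lem:determinacy}
Take integers $q_1,\dots,q_s\ge2$ and a subset $I_{\mathrm{ev}}$ of $\{1,\dots,s\}$. Consider finite measures on the vectors $(e_i)\in\Z_{\ge0}^s$ with $e_i$ even for $i\in I_{\mathrm{ev}}$. If the factorial moments of such a measure satisfy
\[\int\prod_i\prod_{0\le t<j_i}(q_i^{e_i}-q_i^t)\ \ll\ \prod_iq_i^{j_i^2/2}\prod_{i\in I_{\mathrm{ev}}}q_i^{j_i/2}\]
for all $(j_i)$, then they determine the mass of the zero vector.
\end{lem}

\begin{proof}
We have $q^{ej}=\sum_{r\le j}\binom jr_q\prod_{t<r}(q^e-q^t)$, with $\binom jr_q\ll q^{r(j-r)}$. So the moments $\int\prod_iq_i^{e_ij_i}$ are determined and satisfy a bound of the same form. Put $g_i(x)=\prod_{t\ge1}(1-xq_i^{-2t})$ for $i\in I_{\mathrm{ev}}$, and $g_i(x)=\prod_{t\ge1}(1-xq_i^{-t})$ otherwise. Then $\prod_ig_i(q_i^{e_i})$ is nonzero at the zero vector and vanishes at every other permitted vector. The coefficient of $x^j$ in $g_i$ is $O(q_i^{-j(j+1)})$ in the first case and $O(q_i^{-j(j+1)/2})$ in the second. We may therefore integrate this product term by term.
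\end{proof}

\begin{prop}\label{prop:limit}
For each parity, the marked modules $Y(h)$ of the models with that parity converge in distribution. Under the limit, the expected number of surjections to $(N,z)$ is $m(N,z)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:moments}, $\#\Hom(Y(h),M)$ has bounded expectation for every $M$. Applying this to simple modules shows that the distributions are tight. Applying it to $M^2$ gives uniform integrability, so every limit point has the moments $m(N,z)$. We must show that there is at most one limit point with a given parity.

Call a marked module \emph{possible} if it equals $Y(h)$ for some value of some model with this parity. Write $\Hom_0(Y,M)$ for the group of maps sending the marking of $Y$ to $0$. For $Y=Y(h)$, the groups $\Hom_0(Y,M)$ and $\Hom(Y,M^\vee)$ are the kernels of the mutually dual maps $P'(M)\to P^*(M)$ and $P(M^\vee)\to P'^*(M^\vee)$. Hence
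\begin{equation}\label{eq:index}
\#\Hom_0(Y,M)=\nu(M)\,\#\Hom(Y,M^\vee).
\end{equation}

Fix a possible module $(N,z)$. For a possible module $Y$ that surjects onto it, put
\[e_\Sigma=\dim_{k_\Sigma}\Hom_0(Y,\Sigma)-\dim_{k_\Sigma}\Hom_0(N,\Sigma).\]
We claim that $e_\Sigma$ is even for symplectic $\Sigma$. The image of $\Hom(Y,\Sigma)$ in $Q_S(\Sigma)$ contains that of $\Hom(N,\Sigma)$, and the two have the same order by \eqref{eq:index}. So they are equal. For $Y=Y(h)$, the preimage of $Q_S^+(\Sigma)$ in $\Hom(Y,\Sigma)$ is the kernel of $h$ on $P(\Sigma)$. This is the radical of an alternating form over $k_\Sigma$, so the parity prescribes its dimension modulo $2$. The same holds for $N$, and the claim follows.

Now weight a limit point by the number of surjections to $(N,z)$. For $M=\bigoplus\Sigma^{j_\Sigma}$, each surjection $Y\to(N,z)$ extends to a surjection onto $(N\oplus M,z\oplus0)$ in
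\[\#\Hom_0(N,M)\prod_\Sigma\prod_{t<j_\Sigma}(q_\Sigma^{e_\Sigma}-q_\Sigma^t)\]
ways. We also have
\[m(N\oplus M,z\oplus0)=m(N,z)\,\nu(M)\,\#\Hom(N,M^\vee)\,\#\Alt(M).\]
By \eqref{eq:index}, the factorial moments of $(e_\Sigma)$ for the weighted measure are $m(N,z)\,\#\Alt(M)$. By \eqref{eq:alt} and Lemma \ref{lem:determinacy}, the weighted mass of the event that all $e_\Sigma$ vanish is the same for every limit point.

By \eqref{eq:index}, this is the event that $Y$ and $N$ have the same maximal semisimple quotient. Since $R_n$ is finite, there are finitely many marked modules with a given maximal semisimple quotient. Descending induction on $\#N$ now determines the mass of each possible module.
\end{proof}

\begin{rmk}\label{rmk:haar}
Suppose instead that $h$ is uniform among all $R_n$-valued Hermitian forms on $P$. Then the only terms of \eqref{eq:fourier} with nonzero expectation are those where $x$ has isotropic $R$-span, so part (1) of Proposition \ref{prop:moments} holds by \eqref{eq:size}. The proof of Proposition \ref{prop:limit} shows that $Y(h)$ has the same limiting distribution as it does for the models with the same parity.
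\end{rmk}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first show that the forms $h_\chi$ behave like their models.

\begin{prop}\label{prop:compare}
Let $f$ be a bounded function on the isomorphism classes of marked modules. As $\chi$ runs over the typical characters in $\cF(X)$, the average of $f(Y(h_\chi))$ differs by $o(1)$ from the average of the expectation of $f(Y(h))$ in the model attached to $\chi$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:typical}, we may pass freely between the typical characters and the union of the typical grids. For $1\le k\le n$, let $f_k(h)$ be the average of $f(Y(h'))$ over the $R_n$-valued Hermitian forms $h'$ congruent to $h$ modulo $\pi^k$. Then $f_n(h_\chi)=f(Y(h_\chi))$. By Proposition \ref{prop:first}, the average of $f_1(h_\chi)$ is within $o(1)$ of the average over the models. So it suffices to show that $f_{k+1}(h_\chi)-f_k(h_\chi)$ has average $o(1)$ for $1\le k<n$.

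Order $J$ by the intervals of its cells, and divide it into a lower and an upper half. Given $\overline h$, let $v\in P(\overline Y)$ be its universal solution, where $\overline Y=Y(h)/\pi Y(h)$. Call $\overline h$ \emph{good} if every element of $\overline Y$ equals $v_j$ for at least $n$ indices $j$ in each half. By tightness and Proposition \ref{prop:moments}(2), a model is good with probability $1-o(1)$. By Proposition \ref{prop:first}, the same is true of $\overline h_\chi$. It therefore suffices to bound the average over a typical grid of
\[g(h)=\mathbf 1_{\overline h\text{ good}}\cdot\big(f_{k+1}(h)-f_k(h)\big).\]
This is a bounded function on the group of $R_{k+1}$-valued Hermitian forms on $P$, which has order $\exp(O(\cL^{5/2}))$. By Proposition \ref{prop:higher}, we only need to show that every character $\Psi$ in its Fourier expansion is separated.

The forms that vanish modulo $\pi^k$ are the $\pi^k\eta$, where $\eta$ is an $R_1$-valued form with $\eta^*=(-1)^k\eta$. If $\Psi$ occurs in $g$, then $\eta\mapsto\Psi(\pi^k\eta)$ is a nontrivial character that occurs in the Fourier expansion of $\eta\mapsto f_{k+1}(h+\pi^k\eta)$ for some $h$ with $\overline h$ good.

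Take any $R$-linear map $s\colon P\to P'$. Changing $h$ by the automorphism $1+\pi^ks$ of $P$ gives a bijection of solutions that preserves boundary values, so it does not change $f_{k+1}(h)$. Modulo $\pi^{k+1}$, it changes $h$ by
\[\pi^k\big(\overline hs+(-1)^ks^*\overline h\big).\]
By Lemma \ref{lem:forms} and symmetrization, the forms in the bracket include every $\eta$ as above that induces the zero pairing on solutions. So our character factors through the image of $\eta$ in $\overline Y\otimes_R\overline Y$. It is thus given by
\[\Psi(\pi^k\eta)=\ee\big(c(v,\eta v)\big)\]
for a nonzero $R$-balanced pairing $c$ on $\overline Y$, which we may take to be $(-1)^k$-symmetric.

Since $\overline h$ is good, there are $k$ indices $l_t$ in the lower half of $J$ with $v_{l_t}=0$, and there are distinct $i,j$ in the upper half with $c(v_i,v_j)\ne0$. These indices show that $\Psi$ is separated.
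\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local}(2), the parity of $\chi$ is a constant vector plus the sum, over the marked primes of $\chi$, of the vectors $(\dim_{k_\Sigma}\Sigma^{\sigma_q})_\Sigma$. By Lemma \ref{lem:count}, each parity has a limiting density in $\cF(X)$. Propositions \ref{prop:limit} and \ref{prop:compare} then show that $Y(h_\chi)$ converges in distribution, and that the limit has the moments $m(N,z)$. By Proposition \ref{prop:selmer}, the measure $\mu_n$ exists.

Put $M=\Hom_\cE(H,A)$. By the same proposition, $\Hom_\cE(H,\Sel A^\chi)$ is the set of solutions in $M$ with boundary value in $\Hom_\cE(H,\widetilde W)$. Sorting solutions by their span, we find that the expected size of $\Hom_\cE(H,G)$ under $\mu_n$ is
\[\sum_{N\subseteq M}\ \sum_{\beta\in\Alt(N)}\nu(N)\sum_z\ee\langle\beta z^+,z^-\rangle,\]
where $z$ runs over the cocycles in $Q_S(N)$ with class in $\prod_vW_v(N)$. Each class is represented by $\prod_v\#C_v^0(N)/\#H^0(G_v,N^{\chi_v})$ cocycles. Since $Q_S^\pm$ are Lagrangian, we also have
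\[2\langle\beta z^+,z^-\rangle=\sum_{v\in S}\operatorname{inv}_v(z_v\cup_\beta z_v).\]
Replacing $\beta$ by $2\beta$ and using \eqref{eq:nu} gives \eqref{eq:main}.

Finally, we remove the assumption \eqref{eq:large}. Enlarge $S$ so that it holds. This divides the family into finitely many subfamilies, each of which has a density by Lemma \ref{lem:count}. The local conditions at the new places are divisible, so it suffices to check that each new place $q$ contributes the factor $1$ to \eqref{eq:main}. If $\chi_q$ is unramified, then $W_q(N)$ is the unramified subgroup, which is isotropic and has the same order as $H^0(G_q,N^{\chi_q})$. If $\chi_q$ is ramified, Lemma \ref{lem:D} shows that the cocycles over $W_q(N)$ form the graph of a Hermitian form on $Q_q^+(N)$. This graph is isotropic of order $\#C_q^0(N)$, so the same conclusion holds.
\end{proof}

\section{Class groups}\label{sec:class}

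We now prove Theorem \ref{thm:class}. Take $T=\cO[\Theta]$, which is admissible, and take $\cE$ to be its full ring of equivariant endomorphisms. Let $S$ contain the places above $\ell$ and $\infty$ and those ramified in $K$. It suffices to treat each choice of $(\chi_v)_{v\in S}$ separately. We take $W_v$ to be the image of $H^1_{\mathrm{ur}}(G_v,T^{\chi_v}\otimes\Q_\ell)$.

\begin{lem}\label{lem:class}
For all but $o(\#\cF(X))$ characters $\chi\in\cF(X)$, the Pontryagin dual of $\Sel A^\chi$ is isomorphic to $C_\chi$.
\end{lem}

\begin{proof}
Put $A_0=\cO\otimes\Q_\ell/\Z_\ell$. The field change isomorphisms of \cite[Section 4]{MS22} identify $\Sel A^\chi$ with the Selmer group of $A_0^\chi$ over $K$, and they identify the action of $\cE$ with the conjugation action of $\Theta$. The local conditions over $K$ are zero at the places ramified in $L_\chi$ and unramified elsewhere.

Suppose that no element of $K^\times\setminus(K^\times)^\ell$ with all valuations divisible by $\ell$ is an $\ell$th power at every prime not above $\ell$ that ramifies in $L_\chi$. Then \cite[Proposition 7.4]{MS22} gives an exact sequence
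\[0\to\big(\Cl^*L_\chi[\ell^\infty]\big)^{\sigma}\to\Cl^*L_\chi[\ell^\infty]\to\Sel_KA_0^\chi\to0,\]
where $\Cl^*$ denotes the dual of the class group. The surjection is induced by a map of $G_F$-modules, so it is $\Theta$-equivariant. Dualizing gives the conclusion for $\chi$.

Modulo $\ell$th powers, there are finitely many elements to consider in the supposition. None becomes an $\ell$th power in $K(\mu_\ell)$. So for each of them there is a set of primes of $F$ of positive density, split completely in $K(\mu_\ell)$, above each of which it is somewhere not an $\ell$th power. By \eqref{eq:sieve}, almost all $\chi$ ramify at a prime in each of these sets.
\end{proof}

Given a finite $\cO[\Theta]$-module $H$, we apply Theorem \ref{thm:main} to its Pontryagin dual $H^*$. The Galois module $\Hom_\cE(H^*,A)$ is isomorphic to $H$, and $R$ acts on it through $\cO[\Theta]$. So $N$ runs over the $\cO[\Theta]$-submodules of $H$. The operator $\delta_g$ acts on $N$ by $0$ and on $N^\vee$ by $(\kappa(g)-1)/\pi$, which gives the description of $\Alt(N)$ in the introduction.

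\begin{lem}\label{lem:factor}
For every $N$ and $\beta$, the factor of \eqref{eq:main} at $v$ is $1/\#N^{\Theta_v}$ if $v$ is infinite and is $1$ otherwise.
\end{lem}

\begin{proof}
The infinite places are immediate, so take $v$ finite. Only the direct summand $N_v=N^{\Theta_v}$ contributes to $W_v(N)$ or to $H^0(G_v,N^{\chi_v})$. If $\chi_v$ is trivial, then $W_v(N)$ is $H^1_{\mathrm{ur}}(G_v,N_v)$, which is isotropic of order $\#N_v$.

If $\chi_v$ is nontrivial, then $W_v=0$. So $W_v(N)$ consists of the classes of the crossed homomorphisms
\[g\longmapsto\frac{\chi_v(g)-1}{\zeta-1}\,y\qquad(y\in N_v).\]
It is isomorphic to $N_v/\pi N_v$, which has the same order as $H^0(G_v,N^{\chi_v})=N_v[\pi]$. On $N_v$, the pairing $\beta$ takes values in $\mu_{\ell^\infty}(F_v)$. We may assume that this group and $\beta$ are nontrivial. The order of the group is then a multiple of $w$, since $\#\Theta$ is prime to $\ell$. The cup square of the class above is inflated from
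\[H^2\big(\langle\zeta\rangle,\mu_{\ell^\infty}(F_v)\big)\cong\mu_{\ell^\infty}(F_v)/\ell.\]
In additive notation, it is represented there by
\[\sum_{t=0}^{\ell-1}\beta\Big(\frac{\zeta^t-1}{\zeta-1}\,y,\ \zeta^ty\Big)=\beta\Big(\frac{\ell}{\zeta-1}\,y,\ y\Big).\]
This element is killed by $w/\ell$, so it is divisible by $\ell$ in $\mu_{\ell^\infty}(F_v)$. Hence $W_v(N)$ is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Write $m(H)$ for the right hand side of \eqref{eq:class}. By Theorem \ref{thm:main} and the two lemmas, $C_\chi/\pi^nC_\chi$ has a limiting distribution. For $H$ killed by $\pi^n$, the expected number of maps to $H$ under this distribution is $\sum_{N\subseteq H}m(N)$. So the expected number of surjections is $m(H)$.

The ring $\cO[\Theta]$ is a product of matrix rings over unramified extensions of $\cO$. A finite module not killed by $\pi^{n-1}$ therefore surjects onto one of boundedly many uniserial modules $H$ of length $n$. For each $H$, the limiting probability of this is at most $m(H)/\#\Aut(H)$. This tends to $0$ as $n$ grows, because $\#\Alt(H)$ is bounded. The limits for different $n$ thus come from one probability measure $\mu$ on finite modules, which satisfies \eqref{eq:class} and gives the stated densities.

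It remains to prove uniqueness, which also shows that $\mu$ does not depend on $(\chi_v)$. We work modulo $\pi^n$ and argue as in Proposition \ref{prop:limit}, now without markings. Weight a measure satisfying \eqref{eq:class} by the number of surjections to $H$, and put
\[e_\Sigma=\dim_{k_\Sigma}\Hom(G,\Sigma)-\dim_{k_\Sigma}\Hom(H,\Sigma).\]
The factorial moment corresponding to $M=\bigoplus\Sigma^{j_\Sigma}$ is
\[m(H)\cdot\frac{\#\Hom_R(H,M^\vee)}{\#\Hom_R(H,M)}\cdot\frac{\#\Alt(M)}{\prod_{v\mid\infty}\#M^{\Theta_v}}.\]
If $w=1$, this is at most $m(H)$. Otherwise, duality permutes the simple $\cO[\Theta]$-modules. A pair of distinct dual modules with multiplicities $j,j'$ contributes at most
\[q_\Sigma^{jj'+C(j-j')}\ll q_\Sigma^{(j^2+j'^2)/2},\]
where $C$ depends on $H$. A self-dual module that is not symplectic contributes at most $q_\Sigma^{j^2/2}$.

If $\Sigma$ is symplectic, then $\Sigma^{\Theta_v}\ne0$ for every infinite place $v$. This is clear for complex $v$. For real $v$, it holds because complex conjugation multiplies the pairing by $-1$ and so cannot act as the scalar $-1$. Such a module therefore also contributes at most $q_\Sigma^{j^2/2}$.

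Lemma \ref{lem:determinacy} now applies with $I_{\mathrm{ev}}$ empty. As before, descending induction among the modules with a given maximal semisimple quotient determines the measure.
\end{proof}

\end{document}
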